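\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.54cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}

\title[Prescribed rainbow spanning trees and Hamilton cycles]{Hitting times for prescribed rainbow spanning trees \\ and rainbow Hamilton cycles}
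\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the Erd\H{o}s--R\'enyi random graph process on $n$ vertices, let every edge receive a random list of $k$ colours out of $n-1$. Frieze and McKay (for $k=1$) and Bal, Bennett, Frieze and Pra\l{}at (for $k\ge2$) proved that, asymptotically almost surely, \emph{some} rainbow spanning tree exists as soon as the graph is connected and all colours have appeared.

We show that the tree can be prescribed. For every tree $T$ on $n$ vertices with bounded maximum degree, asymptotically almost surely a rainbow copy of $T$ exists as soon as an uncoloured copy exists and all colours have appeared. The uncoloured copy is present by the time the minimum degree is two, and already at the connectivity time if $T$ has at least $n^{\eps}$ leaves. These results hold for every $k$, extend to all larger palettes, and apply also to the Hamilton cycle. In particular, we answer a question of Frieze on the hitting time for rainbow Hamilton cycles, and show that $\frac n2\log n$ is the sharp threshold for every bounded degree spanning tree.
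\end{abstract}

\maketitle

\section{Introduction and the main results}

List the edges of the complete graph on $[n]$ in a uniformly random order, and let $\G(n,m)$ be the graph formed by the first $m$ of them. The resulting sequence is the \textbf{random graph process}; see~\cite{JLR} for background. An event holds \textbf{asymptotically almost surely} (\textbf{a.a.s.}) if its probability is $1-o(1)$ as $n\to\infty$.

Let $W$ be a palette of $q$ colours. Every edge independently receives a uniformly random $k$-element subset of $W$, called its \textbf{list}. A subgraph is \textbf{rainbow} if its edges can be given distinct colours, each from its own list.

Rainbow Hamilton cycles have been studied for $k=1$. Cooper and Frieze~\cite{CF} found them with $O(n\log n)$ edges and $O(n)$ colours. Frieze and Loh~\cite{FL} made both quantities asymptotically optimal, and Ferber and Krivelevich~\cite{FK} reached the exact Hamiltonicity threshold with $(1+o(1))n$ colours. With exactly $n$ colours, $O(n\log n)$ edges suffice, by work of Bal and Frieze~\cite{BF} and Ferber~\cite{Fe}. Frieze~\cite[Section~2.6.1]{Fr} asked whether, for $q=cn$ with $c\ge1$, a rainbow Hamilton cycle appears as soon as the minimum degree is two and $n$ colours are present.

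A prescribed spanning tree of bounded degree is difficult to find even without colours. Montgomery~\cite{Mo} proved that $Cn\log n$ edges suffice for all such trees simultaneously, and Cohen Antonir, Lichev and Zhukovskii~\cite{CLZ} made $C$ independent of the degree bound. The sharp threshold $\frac n2\log n$ was obtained by Hefetz, Krivelevich and Szab\'o~\cite{HKS} for trees with linearly many leaves or with a bare path of linear length. Glebov, Johannsen and Krivelevich (see~\cite{Gl}) proved hitting time results for such trees. For a rainbow copy of a prescribed tree, the general theorem of Bell, Frieze and Marbach~\cite{BFM} gives the threshold up to a constant factor. Related results for other host graphs appear in~\cite{AHPT,Br}.

\bigskip

Fix $\Delta\ge2$. Throughout, $T=T_n$ is either a tree on $n$ vertices with maximum degree at most $\Delta$, or the cycle on $n$ vertices, and $h\in\{n-1,n\}$ is its number of edges. We allow any $q=q(n)\ge h$ and any $1\le k=k(n)\le q$. Consider the events
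\begin{align*}
\cC_m&=\{\G(n,m)\text{ is connected}\},\\
\cD_m&=\{\G(n,m)\text{ has minimum degree at least two}\},\\
\cN_m&=\{\text{at least $h$ colours occur on the lists of }\G(n,m)\},\\
\cT_m&=\{\G(n,m)\text{ contains a copy of }T\},\\
\cR_m&=\{\G(n,m)\text{ contains a rainbow copy of }T\},
\end{align*}
and let $m_\cC,m_\cD,m_\cN,m_\cT,m_\cR$ be the first times at which they hold. Trivially $m_\cR\ge\max\{m_\cT,m_\cN\}$.

For $q=h=n-1$, Frieze and McKay~\cite{FM} (when $k=1$) and Bal, Bennett, Frieze and Pra\l{}at~\cite{BBFP} (when $k\ge2$) proved that a.a.s.\ there is a rainbow spanning tree at time $\max\{m_\cC,m_\cN\}$. Their proofs use matroid intersection, which gives no control over the shape of the tree. We prove a hitting time theorem for each bounded degree shape.

\begin{theorem}\label{thm:main}
For all $T$, $q$ and $k$ as above, a.a.s.
$$m_\cR=\max\{m_\cT,m_\cN\}.$$
\end{theorem}

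\begin{theorem}\label{thm:plain}
For every $T$ as above, a.a.s.\ $m_\cC\le m_\cT\le m_\cD$. If $\eps>0$ is fixed and $T$ is a tree with at least $n^\eps$ leaves, then a.a.s.\ $m_\cT=m_\cC$.
\end{theorem}

Both $m_\cC$ and $m_\cD$ are a.a.s.\ $(1+o(1))\frac n2\log n$, so this is the sharp threshold for every bounded degree spanning tree. Combining the two theorems with the coupon collector estimate gives the following.

\begin{corollary}\label{cor:main}
\leavevmode
\begin{enumerate}
\item If $T$ is a tree with at least $n^\eps$ leaves, then a.a.s.\ $m_\cR=\max\{m_\cC,m_\cN\}$.
\item If $T$ is the cycle, then a.a.s.\ $m_\cR=\max\{m_\cD,m_\cN\}$.
\item If $k=1$ and $q=h$, then for every $T$, a.a.s.\ $m_\cR=m_\cN$. Hence $\Prob(\cR_m)\to\ee^{-\ee^{-c}}$ for $m=\lfloor n(\log n+c)\rfloor$ and fixed $c\in\mathbb R$.
\end{enumerate}
\end{corollary}

Part (i), applied to a balanced binary tree, already contains the hitting time results of~\cite{BBFP,FM} quoted above. Part (ii) answers Frieze's question. Note that $T$ is chosen before the process is run; we do not prove that all bounded degree trees appear simultaneously.

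The proof counts partial copies of $T$. A greedy procedure finds nearly the largest possible number of copies with $o(n)$ missing edges. A family of that size has to be evenly spread over the graph. This lets us exchange an unused vertex and an unused colour for almost any other vertex and colour, and so add the missing edges one by one at a small cost in the count.

Several tools come from earlier work. The passage from a large count to an even spread, the sampling argument of Lemma~\ref{lem:virtual}, and the use of fresh edges at an omitted vertex are adapted from the work of Johansson, Kahn and Vu~\cite{JKV} and Kahn~\cite{K1,K2} on Shamir's problem. Le\'on and Liu~\cite{LL} recently applied that method to loose Hamilton cycles. Those papers delete random edges from a complete hypergraph, whereas we keep the graph fixed and use induction on the number of missing edges of $T$. Lemma~\ref{lem:spread} uses Radhakrishnan's random ordering argument~\cite{Ra}. The greedy procedure uses an argument of Feldman, Friedman and Pippenger~\cite{FFP} and the idea of rolling back (see~\cite{DKN}).

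Section~\ref{sec:typical} collects typical properties of the process. In Section~\ref{sec:condition} we state a sufficient condition for a rainbow copy of $T$ and deduce both theorems from it. Its sufficiency is proved in Section~\ref{sec:proof}.

\section{Typical properties of the process}\label{sec:typical}

Put
$$\la=\log n,\qquad \gamma=\la^{-0.01},\qquad \delta=10^{-3},\qquad D=\la/100,\qquad \ell=\big\lceil\la/\sqrt{\log\la}\,\big\rceil .$$
Implicit constants may depend on $\Delta$. We use the standard Chernoff bounds~\cite{JLR}. In particular, a sum $X$ of independent indicators satisfies
\begin{equation}\label{eq:tails}
\Prob(X\ge x)\le\Big(\frac{\ee\,\E X}{x}\Big)^x,\qquad\text{and}\qquad \Prob(X\le x)\le \ee^{-\E X}\Big(\frac{\ee\,\E X}{x}\Big)^x\quad\text{if }x\le\E X.
\end{equation}

Let $q_0=\lceil n+n^{0.9}\rceil$. It is enough to treat two models:
\begin{itemize}
\item[(U)] $k\le3$, $h\le q\le q_0$, and the lists are uniform;
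\item[(M)] $k=1$, $q=q_0$, and each colour $c$ has a probability $\pi_c\in[1/(2q),2/q]$.
\end{itemize}
Indeed, if $q\le q_0$ and $k>3$, keep three random colours from each list. If $q>q_0$, keep one, and merge the palette into $q_0$ classes whose sizes differ by at most one. A rainbow copy in the new colouring is rainbow in the old one. After either change, a.a.s.\ $m_\cN<m_\cC$: this follows from a union bound in the first case and from Lemma~\ref{lem:typical}(i) below in the second. Theorem~\ref{thm:main} for the new colouring then gives a rainbow copy at time $m_\cT$, which proves it for the old one. In model (U) we put $\pi_c=1/q$.

Give the pairs of vertices independent uniform arrival times in $[0,1]$, and let $G(t)$ be the graph at time $t$. We write $\tau_\cC,\tau_\cD,\tau_\cN,\tau_\cT$ for the hitting times on this scale. Let
$$A=G(0.9\la/n),\qquad G^+=G(3\la/n).$$
A.a.s.\ $\tau_\cC,\tau_\cD\in[0.92\la/n,3\la/n]$ and $\tau_\cN\le3\la/n$.

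Choose a uniformly random \textbf{primary} colour from each list. A \textbf{resource} is a vertex or a colour. An edge \textbf{contains} its ends and its primary colour, and it \textbf{involves} its ends and all colours on its list. Distances between resources are measured in the graph that joins two resources when some edge of $G^+$ involves both. A resource is \textbf{small} if fewer than $\delta\la$ edges of $A$ contain it, and \textbf{large} otherwise. It is \textbf{weak} if fewer than $1.1\delta\la$ edges of $A$ contain it.

Let $R$ consist of the edges that involve no small colour and arrive in the interval
$$\Big(\frac{0.9\la}{n},\ \frac{0.9\la}{n}+\frac{D}{nq\pi_c}\Big],$$
where $c$ is the primary colour of the edge. Then $R\subseteq G(0.92\la/n)\setminus A$. A \textbf{coloured edge} is a pair of vertices together with one colour. We regard $A$ and $R$ as sets of coloured edges, using primary colours.

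Suppose that we reveal the edges of $G^+\setminus R$, with their times and colours. This determines the small resources. Every other pair then belongs to $R$ independently with a common probability $p$, and its colour is uniform among the large colours. If at most $n^{0.79}$ colours are small, then $p=(1+O(n^{-0.1}))D/n$.

Finally, fix sets $V_0\subseteq[n]$ and $W_0\subseteq W$ of size $\lfloor n\la^{-0.45}\rfloor$. A \textbf{spare edge} of a vertex $v$ is an edge of $R$ from $v$ to $V_0$ with colour in $W_0$. Let $\mu=D\la^{-0.9}$.

\begin{lemma}\label{lem:typical}
A.a.s.\ the following hold.
\begin{enumerate}
\item Each resource is involved in at most $30\la$ edges of $G^+$, and any two resources are involved together in at most two. There are between $1$ and $n^{0.11}$ small vertices, and at most $n^{0.79}$ small colours.
\item Within distance two of any resource there are at most four weak resources, at most one small vertex and, in model (U), at most two small colours.
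\item For every set of $s\le n\la^{-12}$ resources, at most $1.1s$ edges of $G^+$ contain two or more of its members.
\item Every set of $s\le n\la^{-1/2}$ vertices spans at most $10s\la^{1/2}$ edges of $G^+$. If $X,Y\subseteq[n]$, $|X|\ge n\la^{-0.8}$ and $|Y|\ge\gamma n$, then at least $\la|X||Y|/(2n)$ pairs in $X\times Y$ are adjacent in $A$.
\item For all $Y\subseteq[n]$ and $C\subseteq W$ of size at least $\gamma^2n$, all but $n\la^{-0.7}$ vertices have $(1\pm\gamma)D|Y||C|/n^2$ edges of $R$ that go to $Y$ and have a colour in $C$.
\item All but $n\la^{-20}$ vertices have between $0.99\mu$ and $1.01\mu$ spare edges. If $X\subseteq[n]$ and $n\la^{-14}\le|X|\le n\la^{-0.56}$, then the spare edges of the vertices of $X$ lead to at least $0.99\mu|X|$ vertices and have at least $0.99\mu|X|$ colours.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a bounded number $s$ of resources, the expected number of edges of $A$ containing at least one of them is at least $(0.225-o(1))s\la$. The constant improves to $0.45$ for colours in model (U), and to $0.9$ for vertices. By~\eqref{eq:tails}, in these three cases the probability that all $s$ resources are weak is at most
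\begin{equation}\label{eq:weak}
n^{-0.217s},\qquad n^{-0.44s},\qquad n^{-0.891s}.
\end{equation}
These bounds remain valid if a bounded number of pairs is ignored.

For (i), the first claim follows from~\eqref{eq:tails}, and the expected number of pairs of resources involved together in three edges is $O(n^2(\la/n)^3)$. The graph $A$ a.a.s.\ has an isolated vertex. The upper bounds on the numbers of small resources follow from~\eqref{eq:weak} and Markov's inequality.

A violation of (ii) is witnessed by a resource and a bounded sequence of edges, each involving a resource seen before. The expected number of such configurations is $n\la^{O(1)}$. Multiplying by the bounds~\eqref{eq:weak} with $s=5,3,2$ respectively gives $o(1)$.

In (iii), the expected number of edges for a given set is $O(s^2\la/n)$. So for some constant $K$ the failure probability is at most
$$\sum_{s\le n\la^{-12}}\Big(\frac{3\ee n}{s}\Big)^s\Big(\frac{Ks\la}{n}\Big)^{1.1s}=o(1).$$
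Similarly, the first claim of (iv) fails with probability at most
$$\sum_{s\le n\la^{-1/2}}\Big(\frac{\ee n}{s}\Big)^s\Big(\frac{s\sqrt\la}{2n}\Big)^{10s\sqrt\la}=o(1).$$
The second fails for given $X,Y$ with probability $\exp(-\Omega(n\la^{0.19}))$, and there are at most $4^n$ choices.

For (v) and (vi), condition on $G^+\setminus R$. If (v) fails, then for some $Y,C$ at least $n\la^{-0.7}/2$ vertices deviate in the same direction. Their total count is a sum of independent variables with values in $[0,2]$. For given sets this has probability $\exp(-\Omega(\gamma^6n\la^{0.3}))$, and there are only $\ee^{O(n)}$ choices of the sets.

A vertex violates the first claim of (vi) with probability $\ee^{-\Omega(\mu)}$, so Markov's inequality applies. For the second claim, consider only spare edges from $X$ to $V_0\setminus X$, and note that $\mu|X|=o(|V_0|)$. The number of these edges, and the number of vertices to which they lead, are both sums of independent indicators with mean $(1+o(1))\mu|X|$. When their colours are revealed in turn, each repeats an earlier one with probability $o(1)$. Hence $X$ fails with probability $\ee^{-\Omega(\mu|X|)}$, while there are $\ee^{O(|X|\log\la)}$ sets of its size.
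\end{proof}

\section{A sufficient condition for the existence of a rainbow copy}\label{sec:condition}

We call the vertices of $T$ \textbf{positions}. A \textbf{frame} is a non-empty set $F$ of at most $n^{0.8}$ positions with the following property: every path of $T$ whose ends are in $F$, and whose interior is non-empty and avoids $F$, has more than $5\ell$ edges.

Let $F$ be a frame with $|F|\le n^{0.12}$, and let $\psi$ be an uncoloured embedding of $T[F]$ into $G(t)$. A vertex is \textbf{finished} if it is the image of a position all of whose neighbours in $T$ belong to $F$. We call $(F,\psi)$ a \textbf{seed} at time $t$ if every vertex of $[n]$ that is not finished is large and has at least $\delta\la/2$ neighbours in $A$ outside $\psi(F)$. This definition does not refer to colours.

\begin{proposition}\label{prop:seed}
Suppose that, on an event of probability $1-o(1)$, a time $\tau_0\in[0.92\la/n,3\la/n]$ and a seed at time $\tau_0$ are chosen as functions of the arrival times alone. Then a.a.s.\ $G(\max\{\tau_0,\tau_\cN\})$ contains a rainbow copy of $T$.
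\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:plain}]
Clearly $m_\cC\le m_\cT$. Take $k=3$ and $q=h$, so that a.a.s.\ $\tau_\cN<0.9\la/n$. It suffices to find a seed at time $\tau_\cD$ or, for the second claim, at time $\tau_\cC$.

At least $n/2$ positions have degree at most two, and a ball of radius $O(\ell)$ in $T$ has $n^{o(1)}$ positions. So we can greedily assign to the small vertices positions of degree at most two, at pairwise distances greater than $5\ell+2$. Let $F$ consist of these positions and their neighbours. Map the neighbours of each chosen position to distinct neighbours of its small vertex in $G(\tau_\cD)$. By Lemma~\ref{lem:typical}(ii), the resulting stars are disjoint and every vertex has at most three neighbours in their union. This is a seed.

At time $(\la-\frac12\log\la)/n$, which a.a.s.\ precedes $\tau_\cC$, the expected number of vertices of degree at most one is $O(\la^{3/2})$. So a.a.s.\ $G(\tau_\cC)$ has at most $\la^2$ vertices of degree one. If $T$ has at least $n^\eps$ leaves, we first assign leaves to these vertices, and then continue as before in $G(\tau_\cC)$.
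\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:plain}, a.a.s.\ $\tau_\cT\in[0.92\la/n,3\la/n]$. Let $\psi$ be the lexicographically first embedding of $T$ into $G(\tau_\cT)$. Start with the set $F$ consisting of the positions of the small vertices and their neighbours in $T$. Repeat the following operations for as long as possible.
\begin{itemize}
\item[(a)] If a path with at most $5\ell$ edges violates the definition of a frame, add its interior to $F$.
\item[(b)] If an unfinished vertex $v$ has more than $\delta\la/2$ neighbours in $A$ inside $\psi(F)$, add $\psi^{-1}(v)$ and its neighbours in $T$ to $F$.
\end{itemize}
While $|F|=o(n)$, operation (a) reduces the number of components of $T[F]$, and operation (b) increases it by at most one. Thus $|F|=O(\ell n^{0.11})$ as long as (b) has been used at most $s=\lceil n^{0.11}\rceil$ times. If (b) were used $s$ times, then $\psi(F)$ would span at least $\delta\la s/4$ edges. Since $\ell=o(\la)$, this contradicts Lemma~\ref{lem:typical}(iii). The procedure therefore stops earlier, and the restriction of $\psi$ to $F$ is a seed at time $\tau_\cT$. Now apply Proposition~\ref{prop:seed}.
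\end{proof}

\section{Proof of Proposition~\ref{prop:seed}}\label{sec:proof}

Put $\tau=\max\{\tau_0,\tau_\cN\}$, $J=\lceil\gamma n\rceil$ and $\Lambda=(D/\ee^2)^n$. A coloured edge is \textbf{legal} if it is an edge of $G(\tau)$ carrying either its primary colour or a small colour from its list. Let $\Gamma$ be the set of legal coloured edges outside $R$. Once $G^+\setminus R$ is revealed, there are only $O(n\la)$ possibilities for $\Gamma$, whatever the value of $\tau$.

For every frame $F$ we fix a \textbf{schedule} that builds $T$ from $T[F]$ in blocks of two kinds:
\begin{itemize}
\item a \textbf{single edge} joins a position already present to a new one;
\item a \textbf{link} is a path with $2\ell+1$ edges whose ends are present and whose interior is new. We add $\ell$ edges from its first end, then $\ell$ edges from its second end, and then the middle edge.
\end{itemize}
Such a schedule exists, with at most $|F|$ links. If $T$ is the cycle, extend along each gap of $F$ until $2\ell+1$ of its edges remain. If $T$ is a tree, root it in $F$. For each component of $T[F]$ not containing the root, take as a link the first $2\ell+1$ edges of the path from that component to the root. By the definition of a frame, these paths are disjoint and meet $F$ only at their lower ends. Now work downwards from the root.

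Let $T_j(F)$ be the graph built when $j$ edges are still missing. A \textbf{partial copy} at \textbf{level} $j$ consists of a frame $F$, an injection $\ph$ of the positions of $T_j(F)$ into $[n]$, and an assignment of distinct colours to the edges of $T_j(F)$, such that
\begin{itemize}
\item[(P1)] every vertex that is unused, or is the image of an end of a missing edge, is large;
\item[(P2)] at least $j$ large colours are unused.
\end{itemize}
We denote the whole object by $\ph$. Its coloured edges need not exist in the random graph. For $j\le J$, let $\cF_j$ be the set of partial copies at level $j$, with any frame, whose coloured edges all lie in $R\cup\Gamma$ and which have at most $5J-4j$ edges in $\Gamma$. Our goal is to show that $\cF_0\ne\emptyset$.

We first colour the seed. We then treat the ranges $j>J$ and $j\le J$ by different methods.

\subsection{Colouring the seed}

Let $(F,\psi)$ be the given seed. Condition on the arrival times, assuming that $G^+$ has maximum degree $O(\la)$ and that $A$ has $(0.45+o(1))n\la$ edges. The lists are still independent, so a.a.s.\ the following hold.
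\begin{itemize}
\item The edges of the seed have distinct primary colours.
\item No edge of $G^+$ meeting $\psi(F)$ involves a small colour.
\item At each vertex, at most one edge of $G^+$ outside the seed has the same primary colour as an edge of the seed.
\item No edge of $G^+$ involves two colours that are involved in no other edge of $A$.
\end{itemize}
Indeed, the failure probabilities are $O(n^{0.24-1})$, $O(\la n^{0.12-0.21})$, $O(\la^2n^{1+2(0.12-1)})$ and at most $n^{1-1.8+o(1)}$, respectively. The second bound is obtained as in~\eqref{eq:weak}, and the last is needed only when $k\ge2$. Give the edges of the seed their primary colours.

In model (U) we also use up all small colours present in $G(\tau)$. By Lemma~\ref{lem:typical}(ii), each of them shares edges with at most one other small colour. By the last property above, we can therefore choose distinct edges of $G(\tau)$, one involving each of these colours. These edges avoid $\psi(F)$. By Lemma~\ref{lem:typical}(ii) again, each meets at most one other, so they form disjoint paths with one or two edges. Greedily assign to them paths of the same lengths in $T$, at distance greater than $5\ell$ from $F$ and from one another. In model (M) we add nothing.

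We obtain a frame $F_0$ and a legal rainbow embedding $\ph_0$ of $T[F_0]$. The word ``finished'' will still refer to the seed. By the properties above and Lemma~\ref{lem:typical}(i),(ii), only $O(1)$ edges at each vertex have been spoiled, so
\begin{equation}\label{eq:room}
\parbox{0.82\textwidth}{every unfinished vertex has at least $\delta\la/3$ edges in $A$ whose other end and colour are both large and unused by $\ph_0$.}
\end{equation}

Every legal rainbow extension of $\ph_0$ along the schedule of $F_0$ is a partial copy. Property (P1) holds because all small vertices are finished. Property (P2) holds in model (U) because at least $h$ colours are present and all small ones among them are used. It holds in model (M) because at least $h$ colours are large.

\subsection{The range $j>J$}

We shall extend $\ph_0$ greedily, turning to a reserve whenever there are too few choices. The reserve is managed by the following lemma, whose proof follows~\cite{FFP}.

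\begin{lemma}\label{lem:online}
Let $\rho$ be sufficiently large and let $\rho'=\lceil2\rho/3\rceil$. Consider a bipartite graph in which every set $X$ of at most $10M$ left vertices satisfies $|N(X)|\ge0.9\rho|X|$. Suppose that left vertices are activated and deactivated one at a time, with at most $M$ active at any moment. Then each vertex $y$ can be given, when activated, a set $S(y)\subseteq N(y)$ of size $\rho'$, kept until it is deactivated, so that the sets of active vertices are disjoint.
\end{lemma}

\begin{proof}
We change the sets $S(y)$, initially empty, one element at a time. Let $S$ be their union. We maintain the condition
$$g(X):=|N(X)\setminus S|-\sum_{y\in X}\big(\rho'-|S(y)|\big)\ge0\qquad\text{whenever }|X|\le10M.$$
It holds initially, and removing an element from a set $S(y)$ preserves it.

Call $X$ tight if $|X|\le10M$ and $g(X)=0$. A tight set satisfies $(0.9\rho-\rho')|X|\le\rho'M$, and so $|X|\le3M$. Since $g$ is submodular, a union of two tight sets is tight. Suppose that $y$ needs another element, and let $X$ be the union of all tight sets avoiding $y$. Then $g(X)=0\le g(X\cup\{y\})$, so $N(y)$ has an element outside $S\cup N(X)$. Add it to $S(y)$. This leaves $g$ unchanged on tight sets and on sets containing $y$, and lowers it by at most one elsewhere.
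\end{proof}

\begin{lemma}\label{lem:greedy}
Let $j_0$ be the largest level at most $J$ at which a block in the schedule of $F_0$ ends. A.a.s.\ $\cF_{j_0}$ has at least $\Lambda\exp(-O(\gamma n\log\la))$ members with frame $F_0$.
\end{lemma}

\begin{proof}
We use only Lemma~\ref{lem:typical} and~\eqref{eq:room}. Let $\rho=\lfloor0.99\mu\rfloor$ and $M=\lfloor n\la^{-0.6}\rfloor$.

\emph{The reserve.} Every unfinished vertex selects $\rho$ of its edges, which we direct away from it. Call the vertex rich if it has between $0.99\mu$ and $1.01\mu$ spare edges, none of which has its head or colour used by $\ph_0$. A rich vertex selects spare edges. The other unfinished vertices, of which there are at most $2n\la^{-20}$, select edges given by~\eqref{eq:room}. The reserve is the set of heads and colours of selected edges. It has size $O(n\la^{-0.45})$.

Let $X$ be a set of at most $10M$ unfinished vertices, and let $N$ be either the set of heads or the set of colours of their selected edges. We claim that $|N|\ge0.9\rho|X|$. If $|X|\le n\la^{-13}$, then Lemma~\ref{lem:typical}(iii), applied to $X$ and to $X\cup N$, gives
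$$(\rho-1.1)|X|\le1.1(|X|+|N|),$$
which suffices. Otherwise all but $o(|X|)$ vertices of $X$ are rich. Each of these discards at most $0.02\mu+1$ spare edges, so the claim follows from Lemma~\ref{lem:typical}(vi).

Apply Lemma~\ref{lem:online} to heads and to colours in parallel. For an active vertex, choose one selected edge for each head it receives, and one for each colour it receives. At least $2\rho'-\rho\ge\rho/3$ edges are chosen both times; call them its private edges. The private edges of all active vertices have distinct heads and distinct colours. We shall use a reserve resource only through a private edge whose tail then stays active for ever. Thus the head and colour of an unused private edge are unused.

\emph{The procedure.} Call a resource free if it is large, unused and outside the reserve. At level $j$ there are at least $j-O(n\la^{-0.45})$ free vertices, and the same bound holds for free colours. Put $d_j=(1-3\gamma)D(j/n)^2$.

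Suppose that the next block, at level $j>J$, is a single edge starting at the vertex $y$. If at least $d_j$ edges of $R$ at $y$ have a free colour and a free other end, use a uniformly random one. Otherwise call the step short, activate $y$ if it is not yet active, and use the first unused private edge of $y$.

Suppose that the next block is a link, and make both its ends active. Let $s=\lfloor M/10\rfloor$ and $b=\lfloor\rho/4\rfloor$, and note that $b^{\ell-1}\ge s$. From the two ends grow disjoint trees of unused private edges, of depths $\ell$ and $\ell-1$, in which the generation $i$ steps before the last has $\lceil s/b^i\rceil$ vertices. This requires activating $o(M)$ vertices. Let $X_1,X_2$ be the last generations, and split the free colours into halves $C_1,C_2$. Since $s>n\la^{-0.7}$, Lemma~\ref{lem:typical}(v) shows that fewer than $\gamma^2n$ free vertices have no edge of $R$ to $X_i$ with colour in $C_i$. So some free vertex has such an edge for both $i=1$ and $i=2$. This gives a rainbow path with $2\ell+1$ edges, which we use for the link. Deactivate the vertices of the two trees that are off this path. All choices for a link are made by a fixed rule.

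\emph{Short steps.} Divide the levels passed so far into $O(\gamma^{-2})$ intervals of length at most $\gamma^2n/2$. Let $Y,C$ be the sets of free vertices and colours at the end of one interval. For every level $j>J$ in it, $|Y|,|C|\ge(1-\gamma)j$. A short step in this interval must therefore start at a vertex that is exceptional for $Y,C$ in Lemma~\ref{lem:typical}(v). A vertex starts at most $\Delta$ steps, so there are $O(\gamma^{-2}n\la^{-0.7})=o(M)$ short steps in total. The links have $O(\ell n^{0.8})$ edges. Hence fewer than $M$ vertices are ever active, and the procedure always reaches level $j_0$. The result has at most $M\le J$ edges outside $R$, so it belongs to $\cF_{j_0}$.

The outcome determines all the random choices, and $1\le d_j\le D$ for $J<j\le h$. So each outcome has probability at most $D^M\prod_{j=J+1}^hd_j^{-1}$. Since $\prod_{j\le n}(j/n)\ge\ee^{-n}$, the number of outcomes is at least $\Lambda\exp(-O(\gamma n\log\la))$.
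\end{proof}

\subsection{Large families of partial copies}

Call a family \textbf{$i$-abundant} if it has at least $\Lambda\exp(-i\sqrt\gamma\,n)$ members. Call $R$ \textbf{typical} if each resource is contained in at most $30\la$ of its edges and it satisfies parts (iii) and (v) of Lemma~\ref{lem:typical}. In a typical $R$, all but $o(n)$ vertices have degree $(1+o(1))D$. In particular, there are $(1+o(1))nD^i$ directed paths with $i$ edges, for $i=1,2$.

Let $\cA$ be a family of partial copies at a common level $j\le J$, and let $\Gamma'$ be a set of coloured edges. The pair $(\cA,\Gamma')$ is \textbf{admissible} if $\Gamma'$ has at most $\la^2$ edges at each vertex and every member of $\cA$ has at most $6J$ edges in $\Gamma'$. We write $\cA[H]$ for the set of members whose coloured edges all lie in $H\cup\Gamma'$.

In this subsection we fix a root of $T$. If $T$ is the cycle, we first set one edge aside and root the remaining path at an end. Let $u'$ denote the parent of $u$. For a given $i\in\{1,2\}$, the position $u$ \textbf{sees} the image of the downward path with $i$ edges that ends at $u$, provided this path exists and is present.

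\begin{lemma}\label{lem:spread}
Let $R$ be typical, let $(\cA,\Gamma')$ be admissible, and let $\cX\subseteq\cA[R]$ be $3$-abundant. Let $U$ be a set of positions, and let $B$ consist of a fraction $\sigma$ of the directed paths of $R$ with $i\in\{1,2\}$ edges. Then the number of $u\in U$ that see a member of $B$, averaged over $\cX$, is $\sigma|U|+o(n)$. The error term is uniform over all these choices.
\end{lemma}

\begin{proof}
Partition the rooted tree into at most $n/\la^2+1$ subtrees, called pieces, with $O(\la^2)$ positions each. For $\ph\in\cX$, let $e_u$ be the image of the edge $u'u$, directed towards $\ph(u)$. Call $u$ regular if $u$, $u'$ and $u''$ lie in one piece and both $e_u$ and $e_{u'}$ are present and belong to $R$. Only $O(\gamma n)$ positions are irregular.

For each position $u$, let $f_u(e',e)\in[0,1]$ be a function of two consecutive directed edges of $R$. Let $\bar f_u(e')$ be its average over the edges $e$ leaving the head of $e'$, and put
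$$S(\ph)=\sum_{u\text{ regular}}\big(f_u(e_{u'},e_u)-\bar f_u(e_{u'})\big).$$
We first prove that, for $|s|\le1$,
\begin{equation}\label{eq:mgf}
\sum_{\ph\in\cX}\ee^{sS(\ph)}\le\Lambda\,\ee^{s^2n+o(n)}.
\end{equation}

Consider the following random attempt to generate a member of $\cX$. Guess the frame and the set of irregular positions uniformly, among $\ee^{o(n)}$ possibilities. Give the pieces independent uniform labels in $[0,1]$. Process the pieces in decreasing order of label, treating the present positions of each from the top down as follows.
\begin{itemize}
\item If $u$ is the top of its piece, or $u'u$ is missing, guess $\ph(u)$ uniformly. Guess also the colour of $u'u$ if this edge is present. There are $O(n/\la^2)$ such positions, since $T_j(F)$ has at most $|F|$ components.
\item For any other irregular $u$, guess $e_u$ uniformly among the $O(\la^2)$ edges of $R\cup\Gamma'$ at $\ph(u')$.
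\item If $u$ is regular, call an edge of $R$ at $\ph(u')$ available if neither its other end nor its colour has been chosen yet. Choose an available edge $e$ with probability proportional to the weight $\exp(sf_u(e_{u'},e))$.
\end{itemize}
At the end, guess the colour of the edge set aside, if it is present. The attempt is abandoned if some choice is impossible.

Fix $\ph\in\cX$, and let $Q(\ph)$ be the probability of generating it, given the labels. The uniform guesses together contribute a factor $\ee^{-o(n)}$. Say that $\ph(u)$ and the colour of $e_u$ belong to the piece of $u$. For regular $u$, call an edge of $R$ at $\ph(u')$ plain if its two ends and its colour belong to three different pieces, and let $b_u$ count the edges at $\ph(u')$ that are not plain. Only $O(\gamma n)$ resources belong to no piece. By Lemma~\ref{lem:typical}(iii), only $O(n)$ edges of $R$ contain two resources of the same piece. Hence $\sum_ub_u=O(\gamma n\la)=o(nD)$.

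Given that the piece of $u$ has label $t$, a plain edge is available with probability $t^2$. Let $D_u=\max\{D,\deg_R\ph(u')\}$. By Hoeffding's lemma, the total weight of the edges at $\ph(u')$ is at most $D_u\exp(s\bar f_u+s^2)$, where $\bar f_u=\bar f_u(e_{u'})$. So the expected weight of the available edges, given $t$, is at most
$$D_u\exp(s\bar f_u+s^2)\big(t^2+\ee^2b_u/D\big).$$
We have $\int_0^1\log(t^2+x)\,dt\le-2+4\sqrt x$ for $x\ge0$. Also $\sum_u\sqrt{b_u/D}=o(n)$ by the Cauchy--Schwarz inequality, and $\sum_u\log(D_u/D)=o(n)$ because $R$ is typical. Jensen's inequality now gives
$$\log\E\,Q(\ph)\ge\E\log Q(\ph)\ge sS(\ph)-s^2n-n\log(D/\ee^2)-o(n).$$
Since $\sum_\ph\E\,Q(\ph)\le1$, this proves~\eqref{eq:mgf}. As $|\cX|\ge\Lambda\ee^{-o(n)}$, Jensen's inequality and~\eqref{eq:mgf}, with small $s$ of either sign, show that the average of $S$ over $\cX$ is $o(n)$.

Let $g_0(e',e)$ be the indicator of $e\in B$ if $i=1$, and of $(e',e)\in B$ if $i=2$. Let $g_1(e')$ be its average over $e$. Let $g_2(v)$ be the average of $g_1$ over the edges leaving $v$, and let $g_3(v)$ be the average of $g_2$ over the neighbours of $v$ in $R$. Empty averages are zero. Consider the sums
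$$\sum_{u\in U}g_0(e_{u'},e_u),\qquad\sum_{u\in U}g_1(e_{u'}),\qquad\sum_{u\in U}g_2(\ph(u'')),\qquad\sum_{u\in U}g_3(\ph(u''')),$$
omitting the $o(n)$ terms for which $u$, $u'$ or $u''$ is irregular or undefined. The averages over $\cX$ of consecutive sums differ by $o(n)$. To see this, apply the previous paragraph three times. Take $f_w$ to be $g_0(e',e)$, then $g_1(e)$, and then the value of $g_2$ at the head of $e$, multiplied in each case by $\Delta^{-2}$ times the number of $u\in U$ with $w=u$, $w=u'$ and $w=u''$, respectively.

The degree estimates for $R$ show that $g_2$ has mean $\sigma+o(1)$ over $[n]$. Split $[0,1]$ into $\lceil1/\gamma\rceil$ equal intervals. Apply Lemma~\ref{lem:typical}(v), with $C=W$, to $Y=[n]$ and to those preimages of these intervals under $g_2$ that have size at least $\gamma^2n$. This gives $g_3(v)=\sigma+o(1)$ for all but $o(n)$ vertices $v$. Each vertex appears $O(1)$ times in the last sum, which therefore equals $\sigma|U|+o(n)$.
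\end{proof}

Fix $r\in\{1,2\}$ such that at least $n/4$ positions have degree $r$ in $T$. A \textbf{pattern} is a directed path in $K_n$ with large colours on its edges, of one of two kinds. An \textbf{edge pattern} has one edge, and it \textbf{occurs} in $\ph$ if $\ph$ uses this coloured edge. A \textbf{star pattern} has $r$ edges, and its second vertex is its centre. It \textbf{occurs} in $\ph$ if $\ph$ uses its coloured edges and its centre is the image of a position of degree $r$ in $T$.

\begin{corollary}\label{cor:spread}
Let $R$ and $\cX$ be as in Lemma~\ref{lem:spread}.
\begin{enumerate}
\item For each kind, all but a fraction $o(1)$ of the patterns lying in $R$ occur in at least $\la^{-3}|\cX|$ members of $\cX$.
\item Only $o(n)$ edges of $R$ are used by more than a quarter of the members of $\cX$.
\end{enumerate}
\end{corollary}

\begin{proof}
For edge patterns let $U$ be the set of all positions. For star patterns let $U$ be the set of leaves if $r=1$, and the set of children of positions of degree two if $r=2$. Then $|U|\ge n/5$, and a pattern seen by a member of $U$ occurs. Let $B$ be the set of patterns violating (i). On average, $O(\la^{-3}nD^2)=o(n)$ of them occur, so $\sigma=o(1)$.

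For (ii), at most $4n$ edges are in question. Let $B$ consist of both orientations of each, so that $\sigma=o(1)$, and let $U$ be the set of all positions. Lemma~\ref{lem:spread} gives $|B|/8-1\le o(n)$.
\end{proof}

We now pass from patterns in $R$ to arbitrary patterns, adapting a sampling argument of Kahn~\cite{K1}. For an admissible pair $(\cA,\Gamma')$, let $w_H(P)$ be the number of members of $\cA[H\cup P]$ in which the pattern $P$ occurs.

\begin{lemma}\label{lem:virtual}
Fix $\eta,K>0$. Condition on $G^+\setminus R$, assuming that at most $n^{0.79}$ colours are small, and fix an admissible pair $(\cA,\Gamma')$. For $n\ge n_0(\eta,K,\Delta)$, the following holds with probability at least $1-n^{-K}$. If $R$ is typical and $\cA[R]$ is $2$-abundant, then all but a fraction $\eta$ of the patterns $P$ of each kind satisfy
$$w_R(P)\ge\la^{-5}|\cA[R]|.$$
\end{lemma}

\begin{proof}
Fix a kind, whose patterns have $i$ edges, and call $R$ bad if the assertion fails for this kind. Let $t=\lceil K'\la\rceil$, where $K'$ is a large constant. Fix a bad $R$, put $\cX=\cA[R]$, and sample patterns $P_1,\dots,P_t$ independently and uniformly from those lying in $R$. A given edge lies in a given $P_s$ with probability $O(1/(n\la))$. So with probability $1-o(1)$ the sampled patterns are edge-disjoint. Let $H$ be obtained from $R$ by deleting their edges.

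We claim that $w_H(P_1)\ge\la^{-4}|\cX|$ with probability $1-o(1)$. Let $\cX_1$ consist of the members of $\cX$ in which $P_1$ occurs. By Corollary~\ref{cor:spread}(i), we may assume that $|\cX_1|\ge\la^{-3}|\cX|$. For $s=2,\dots,t$, obtain $\cX_s$ from $\cX_{s-1}$ by removing the members that use an edge of $P_s$. Let $\xi_s$ be the fraction removed, and stop if $\xi_s>1/2$.

Until we stop, the families have size at least $2^{-t}\la^{-3}|\cX|$, so they are $3$-abundant. Given the past, Corollary~\ref{cor:spread}(ii) shows that $\Prob(\xi_s>1/2)=o(1/\la)$. Also $\E\xi_s=O(1/\la)$, because a member has at most $n$ edges. Hence, with probability $1-o(1)$, we never stop and $\sum_s\xi_s\le\frac12\log\la$. In that case
$$w_H(P_1)\ge|\cX_t|\ge\ee^{-2\sum_s\xi_s}|\cX_1|\ge\la^{-4}|\cX|,$$
as claimed. By symmetry, the claim holds for every $P_s$.

Let $N$ be the largest power of two not exceeding $\la^{-4}|\cX|$, and call a pattern $P$ light if $w_H(P)<N$. Since $R$ is bad and $w_H\le w_R$, at least a fraction $\eta$ of all patterns are light. By the claim and Markov's inequality, with probability $1-o(1)$ fewer than $\eta t/2$ of the $P_s$ are light. Thus each bad $R$ yields at least $\frac12((1-o(1))nD^i)^t$ edge-disjoint sequences $(P_1,\dots,P_t)$ with these two properties.

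Now count in the other order. There are $O(n\la)$ possible values of $N$, and $(1+o(1))n^{2i+1}$ patterns. Given $H$ and $N$ for which at least a fraction $\eta$ of the patterns are light, Chernoff's bound shows that at most a fraction $\ee^{-\eta t/8}$ of all sequences have fewer than $\eta t/2$ light terms. Moreover, for the sequences counted above,
$$\Prob(R=H\cup P_1\cup\dots\cup P_t)=\big((1+o(1))D/n^2\big)^{it}\,\Prob(R=H).$$
Summing over $H$, $N$ and the sequences gives
$$\Prob(R\text{ is bad})\le O(n\la)\,(1+o(1))^t\,\ee^{-\eta t/8}.$$
This is at most $n^{-K}/2$ if $K'$ is large enough.
\end{proof}

\subsection{The range $j\le J$}

Let $Z$ be a set of at most three resources. Call an edge of $A$ \textbf{hidden} if it contains a member of $Z$. Let $\cI_Z$ record all other edges of $G^+$, with their times and colours. An object is \textbf{$Z$-describable} if, whenever the properties in Lemma~\ref{lem:typical} hold, it belongs to a list of $n^{O(1)}$ candidates computed from $\cI_Z$ by a fixed rule.

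The set of small resources is $Z$-describable. Indeed, a resource outside $Z$ is contained in at most six hidden edges. If ignoring these changes its status, then it is weak and adjacent to a member of $Z$, and there are at most twelve such resources. It follows that $R$ is $Z$-describable. So is the set $\Gamma_Z$ of members of $\Gamma$ lying on edges that are not hidden, since we need only specify how many such edges have arrived by time $\tau$. Any function of these objects and of a bounded number of resources, coloured edges and integers of polynomial size is also $Z$-describable.

\begin{lemma}\label{lem:hidden}
Fix a rule as above and a function $\eta=\eta(n)\to0$. A.a.s., for every $Z$ and $z\in Z$, every $Z$-describable set of at most $\eta n^2$ coloured edges containing $z$ has only $o(\la)$ members in $A$, with a uniform error term.
\end{lemma}

\begin{proof}
Given $\cI_Z$, the unrecorded pairs are independent, and each is a hidden edge of a given colour with probability $O(\la/n^2)$. So for any candidate set of the stated form, the number of its members in $A$ is a sum of independent indicators with mean $O(\eta\la)$. By~\eqref{eq:tails}, it exceeds $\la/\sqrt{\log(1/\eta)}$ with probability $n^{-\omega(1)}$. Take a union bound.
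\end{proof}

A partial copy at level $j\ge1$ has \textbf{phase} $*$ if its next block is a single edge. Its \textbf{tip} is then the image of the present end of that edge. It has phase $i\in\{0,\dots,2\ell\}$ if its next edge is edge number $i+1$ of a link. It then has two tips, in order, namely the images of the ends of the missing part of the link. All tips are large, by (P1).

A \textbf{class} consists of all members of some $\cF_j$ that have a prescribed phase and prescribed tips and, if the phase is not $*$, leave a prescribed large colour $c_0$ unused. The frame is not prescribed, so there are only $n^{O(1)}$ classes. Put
$$\theta_j=(j/n)^2\la^{-\Delta-15}.$$
The next lemma is the main step of the proof.

\begin{lemma}\label{lem:extend}
A.a.s.\ the following holds for every $1$-abundant class $\cK$ at a level $1\le j\le J$ whose phase is not $2\ell$. Let $y$ be the tip from which the next edge starts. For all but $o(\la)$ neighbours $a$ of $y$ in $A$, there are at least $\theta_j|\cK|$ members of $\cF_{j-1}$ that have the prescribed phase and tips when restricted to level $j$, map the next edge to $ya$, and leave $c_0$ unused (if $c_0$ is prescribed).
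\end{lemma}

\begin{proof}
Every member of $\cK$ has at least $j/2$ unused vertices, and at least $j/2$ unused large colours other than $c_0$. So there are a large vertex $x$ and a large colour $c\ne c_0$ that are both unused in at least $(j/(3n))^2|\cK|$ members. Let $Z=\{x,y,c\}$.

Such a member uses at most $\Delta+4$ hidden edges. It uses none at $x$ and at most $\Delta$ at $y$. It can use an edge of primary colour $c$ only with a small colour adjacent to $c$, and there are at most four of these colours. There are thus $O(\la^{\Delta+4})$ possibilities for its set of coloured hidden edges. Let $E$ be the most frequent one, and put $\Gamma'=\Gamma_Z\cup E\subseteq\Gamma$.

Let $\cA$ be the family of all partial copies at level $j$ that have the prescribed phase and tips, leave $x$, $c$ and $c_0$ unused, and have at most $5J-4j$ edges in $\Gamma'$. Then $(\cA,\Gamma')$ is admissible and
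$$|\cA[R]|\ge\la^{10}\theta_j|\cK|.$$

Apply Lemma~\ref{lem:virtual} to $(\cA,\Gamma')$ and star patterns. For each star pattern $P_1$, apply it again to edge patterns, using the members of $\cA$ in which $P_1$ occurs and the set $\Gamma'\cup P_1$. Given $G^+\setminus R$, only $n^{O(1)}$ admissible pairs can arise in this way. So a.a.s.\ all these applications succeed, with some $\eta=\eta(n)$ tending to zero slowly.

Consider tuples
$$\big((a,\alpha),\,(b_1,\beta_1),\dots,(b_r,\beta_r),\,(v,v')\big),$$
where Latin letters are vertices and Greek letters are colours. Let $P_1$ be the star pattern with centre $a$ whose edges $ab_i$ have colours $\beta_i$. Let $P_2$ be the edge pattern $vv'$ with colour $\alpha$. Call the tuple good if both of the following hold.
\begin{itemize}
\item Its entries are distinct, large, and different from $x$, $c$, $c_0$ and the tips.
\item There are at least $\la^{-10}|\cA[R]|$ members of $\cA[R\cup P_1\cup P_2]$ in which $P_1$ and $P_2$ both occur.
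\end{itemize}
By the previous paragraph, all but a fraction $\eta_1=o(1)$ of the tuples are good. The set of good tuples is $Z$-describable.

We want a good tuple for which $A$ contains the coloured edges
\begin{equation}\label{eq:real}
(ya,\alpha),\qquad(xb_1,\beta_1),\dots,(xb_r,\beta_r),\qquad(vv',c).
\end{equation}
Call an initial segment consisting of $i$ of the $r+2$ pairs safe if at most a fraction $\eta_1^{1/2^i}$ of its completions are not good. The empty segment is safe, and a safe complete tuple is good. By Markov's inequality, a safe segment has only $o(n^2)$ unsafe continuations by one pair. These correspond, as in~\eqref{eq:real}, to a $Z$-describable set of coloured edges containing $y$, $x$ or $c$. By Lemma~\ref{lem:hidden}, only $o(\la)$ of them lie in $A$. Hence all but $o(\la)$ edges $(ya,\alpha)$ of $A$ give a safe first pair. Since $x$ and $c$ are large, each of these extends to a good tuple satisfying~\eqref{eq:real}.

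Fix such a tuple, and take any of the partial copies counted in the definition of goodness. Make three changes.
\begin{itemize}
\item Put $x$ in the position of $a$, keeping the colours $\beta_i$. This releases $a$.
\item Recolour $vv'$ with $c$. This releases $\alpha$.
\item Map the next edge of the schedule to $ya$, with colour $\alpha$.
\end{itemize}
The former position of $a$ has degree $r$, so $P_1$ accounts for all its edges. The coloured edges of $P_1$ and $P_2$ have now disappeared, and the new ones are the $r+2\le4$ edges in~\eqref{eq:real}. The result is legal and rainbow, and has at most $5J-4(j-1)$ edges in $\Gamma$. The only newly used resources are $x$ and $c$, and $a$ is large, so (P1) and (P2) hold. Thus the result is a member of $\cF_{j-1}$ with the required properties. For a fixed tuple the operation is injective, so we obtain at least $\la^{-10}|\cA[R]|\ge\theta_j|\cK|$ members.
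\end{proof}

We can now finish the proof of Proposition~\ref{prop:seed}. For $j\ge1$, let $\cF_j^\circ$ consist of the members of $\cF_j$ with phase $*$ or $0$, and let $\cF_0^\circ=\cF_0$. Starting from the level $j_0$ of Lemma~\ref{lem:greedy}, we repeatedly pass from a level $j\ge1$ to a level $j'<j$ with
\begin{equation}\label{eq:step}
|\cF_{j'}^\circ|\ge|\cF_j^\circ|\prod_{i=j'+1}^{j}\frac{\theta_i}{\la}.
\end{equation}
Note that $\prod_{i=1}^J(\theta_i/\la)=\exp(-O(\gamma n\log\la))$ and $\gamma\log\la=o(\sqrt\gamma)$. By Lemma~\ref{lem:greedy} and induction, every class to which we apply Lemma~\ref{lem:extend} below is therefore $1$-abundant.

\subsubsection*{Case 1: at least half of $\cF_j^\circ$ has phase $*$}

Divide these members into classes by their tip, and discard the classes with fewer than $|\cF_j^\circ|/(4n)$ members. Apply Lemma~\ref{lem:extend} to each remaining class; a suitable neighbour exists because the tip is large. Different classes give different members of $\cF_{j-1}^\circ$, since a member determines its frame and hence its tip at level $j$. So $|\cF_{j-1}^\circ|\ge\theta_j|\cF_j^\circ|/4$, which gives~\eqref{eq:step} with $j'=j-1$.

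\subsubsection*{Case 2: at least half of $\cF_j^\circ$ has phase $0$}

Some class of phase $0$, with tips $y,y'$ and unused colour $c_0$, has at least $N_0=n^{-4}|\cF_j^\circ|$ members. Put $N_i=N_0\theta_j\theta_{j-1}\cdots\theta_{j-i+1}$. Let $\cK_i(a,a')$ be the class at level $j-i$ with phase $i$, tips $a,a'$ and unused colour $c_0$. For $0\le i\le\ell$, let
$$Y_i=\{a:|\cK_i(a,y')|\ge N_i\}.$$
Then $y\in Y_0$. Every vertex of $Y_i$ is large, and by Lemma~\ref{lem:extend}, for $i<\ell$, all but $o(\la)$ of its neighbours in $A$ lie in $Y_{i+1}$.

If $|Y_i|\le n\la^{-0.8}$, then $|Y_{i+1}|\ge\la^{1/4}|Y_i|$. Otherwise Lemma~\ref{lem:typical}(iv) would allow only $20\la^{3/4}|Y_i|$ edges inside $Y_i\cup Y_{i+1}$, whereas there are at least $\delta\la|Y_i|/3$. If $|Y_i|\ge n\la^{-0.8}$, then the second part of Lemma~\ref{lem:typical}(iv), applied to $Y_i$ and the complement of $Y_{i+1}$, gives $|Y_{i+1}|=n-o(n)$. Since $\la^{(\ell-1)/4}>n$, we conclude that $|Y_\ell|=n-o(n)$.

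For each $a\in Y_\ell$, repeat this argument from the second tip. It follows that $|\cK_{2\ell}(a,a')|\ge N_{2\ell}$ for all but $o(n^2)$ pairs $(a,a')$.

Let $N$ be the largest power of two not exceeding $N_{2\ell}$; it has $O(n\la)$ possible values. Take $Z=\{c_0\}$. The members of the classes $\cK_{2\ell}(a,a')$ can use hidden edges only with small colours, and by Lemma~\ref{lem:typical}(i),(ii) there are at most eight such coloured edges. Hence the set of coloured edges $(aa',c_0)$ for which $\cK_{2\ell}(a,a')$ or $\cK_{2\ell}(a',a)$ has fewer than $N$ members is $Z$-describable. It has size $o(n^2)$, and $c_0$ is large. By Lemma~\ref{lem:hidden}, $A$ contains an edge $aa'$ of colour $c_0$ outside this set.

Adding this edge completes the link in every member of $\cK_{2\ell}(a,a')$. We obtain at least $N_{2\ell}/2$ members of $\cF^\circ_{j-2\ell-1}$. Since $\la^{2\ell+1}\ge2n^4$, this gives~\eqref{eq:step} with $j'=j-2\ell-1$.

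\bigskip

The induction ends at level $0$ with $\cF_0\ne\emptyset$. Any member of $\cF_0$ is a rainbow copy of $T$ in $G(\tau)$. This proves Proposition~\ref{prop:seed}, and with it Theorems~\ref{thm:main} and~\ref{thm:plain}. \qed

\begin{thebibliography}{99}

\bibitem{AHPT} E.~Aigner-Horev, D.~Hefetz, Y.~Person and M.~Trushkin, Exact-palette rainbow embeddings in uniformly coloured pseudorandom graphs, arXiv:2609.30304.

\bibitem{BBFP} D.~Bal, P.~Bennett, A.~Frieze and P.~Pra\l{}at, Power of $k$ choices and rainbow spanning trees in random graphs, arXiv:1410.3405.

\bibitem{BF} D.~Bal and A.~Frieze, Rainbow matchings and Hamilton cycles in random graphs, \emph{Random Structures Algorithms} 48 (2016), 503--523.

\bibitem{BFM} T.~Bell, A.~Frieze and T.~G.~Marbach, Rainbow thresholds, arXiv:2104.05629.

\bibitem{Br} P.~Bradshaw, Rainbow spanning trees in random subgraphs of dense regular graphs, arXiv:2102.12012.

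\bibitem{CLZ} A.~Cohen Antonir, L.~Lichev and M.~Zhukovskii, Universality in random graphs via optimal linking systems: trees and beyond, arXiv:2608.06358.

\bibitem{CF} C.~Cooper and A.~Frieze, Multi-coloured Hamilton cycles in random edge-coloured graphs, \emph{Combin. Probab. Comput.} 11 (2002), 129--134.

\bibitem{DKN} N.~Dragani\'c, M.~Krivelevich and R.~Nenadov, Rolling backwards can move you forward: on embedding problems in sparse expanders, \emph{Trans. Amer. Math. Soc.} 375 (2022), 5195--5216.

\bibitem{FFP} P.~Feldman, J.~Friedman and N.~Pippenger, Wide-sense nonblocking networks, \emph{SIAM J. Discrete Math.} 1 (1988), 158--173.

\bibitem{Fe} A.~Ferber, Closing gaps in problems related to Hamilton cycles in random graphs and hypergraphs, \emph{Electron. J. Combin.} 22 (2015).

\bibitem{FK} A.~Ferber and M.~Krivelevich, Rainbow Hamilton cycles in random graphs and hypergraphs, arXiv:1506.02929.

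\bibitem{Fr} A.~Frieze, Hamilton cycles in random graphs: a bibliography, arXiv:1901.07139.

\bibitem{FL} A.~Frieze and P.-S.~Loh, Rainbow Hamilton cycles in random graphs, \emph{Random Structures Algorithms} 44 (2014), 328--354.

\bibitem{FM} A.~Frieze and B.~D.~McKay, Multicoloured trees in random graphs, \emph{Random Structures Algorithms} 5 (1994), 45--56.

\bibitem{Gl} R.~Glebov, \emph{On Hamilton cycles and other spanning structures}, PhD thesis, Freie Universit\"at Berlin, 2013.

\bibitem{HKS} D.~Hefetz, M.~Krivelevich and T.~Szab\'o, Sharp threshold for the appearance of certain spanning trees in random graphs, \emph{Random Structures Algorithms} 41 (2012), 391--412.

\bibitem{JLR} S.~Janson, T.~\L{}uczak and A.~Ruci\'nski, \emph{Random Graphs}, Wiley, New York, 2000.

\bibitem{JKV} A.~Johansson, J.~Kahn and V.~Vu, Factors in random graphs, \emph{Random Structures Algorithms} 33 (2008), 1--28.

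\bibitem{K1} J.~Kahn, Asymptotics for Shamir's problem, \emph{Adv. Math.} 422 (2023), 109019.

\bibitem{K2} J.~Kahn, Hitting times for Shamir's problem, \emph{Trans. Amer. Math. Soc.} 375 (2022), 627--668.

\bibitem{LL} J.~Le\'on and X.~Liu, Hitting time for loose Hamilton cycles in the random hypergraph process, arXiv:2610.29894.

\bibitem{Mo} R.~Montgomery, Spanning trees in random graphs, \emph{Adv. Math.} 356 (2019), 106793.

\bibitem{Ra} J.~Radhakrishnan, An entropy proof of Bregman's theorem, \emph{J. Combin. Theory Ser. A} 77 (1997), 161--164.

\end{thebibliography}

\end{document}
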